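\documentclass[a4paper,12pt]{article}
\usepackage[centertags]{amsmath}
\usepackage{amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ep}{\epsilon}
\newcommand{\jy}{\langle y\rangle}
\DeclareMathOperator{\sing}{sing}

\begin{document}
\title{Everywhere discontinuous harmonic map flows from a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
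Almost every time slice of a weak harmonic map flow on a surface is continuous, by the regularity theory for Rivi\`ere's equation. We show that this yields no regularity in space-time. There is a weak flow from the flat two-torus into a closed manifold, with smooth initial data, which is smooth on almost every time slice and discontinuous at every point. Partial regularity also fails when the energy is bounded: a closed set lies in the singular set of some flow of bounded energy exactly when its projection to the time axis is nowhere dense.
\end{abstract}

\section{Introduction}

Let $\T=\R^2/\Z^2$ be the flat torus, and let $(N,g)$ be a closed Riemannian manifold, isometrically embedded in Euclidean space with second fundamental form $A$. Suppose $u:\T\times I\to N$ is a weak solution of the harmonic map flow
\begin{equation}\label{flow}
\partial_t u=\Delta u+A(u)(\nabla u,\nabla u)
\end{equation}
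on a time interval $I$. This means that $\nabla u$ and $\partial_t u$ lie in $L^2_{loc}$ and that \eqref{flow} holds in distributions. We write $E(u(t))=\frac12\int_\T|\nabla u(\cdot,t)|^2$ for the energy. At almost every time, $u(t)$ solves Rivi\`ere's equation
\begin{equation}\label{riv}
-\Delta u=\Omega.\nabla u+f
\end{equation}
with $\Omega$ antisymmetric, $|\Omega|\le C|\nabla u|$ and $f=-\partial_t u\in L^2$. The theory of this equation, which grew out of the work of H\'elein \cite{helein} and Rivi\`ere \cite{riviere_inv}, was extended to nonzero $f$ by Rupflin \cite{rupflin} and brought to its optimal form by Sharp and Topping \cite{ST}. It shows that almost every $u(t)$ lies in $W^{2,2}$. The natural next question is how much regularity $u$ has as a function of space and time.

The answer is known if one restricts how the energy may increase. Struwe \cite{struwe} constructed a global weak solution which is smooth away from finitely many points, and Chang, Ding and Ye \cite{CDY} showed that such points occur. Freire \cite{freire} proved that every weak solution with nonincreasing energy is Struwe's, and Rupflin \cite{rupflin} used \eqref{riv} to allow small upward jumps. Other weak solutions exist. Topping \cite{topping_reverse} and Bertsch, Dal Passo and van der Hout \cite{BDH} found equivariant flows in which a bubble is created on the axis of symmetry. D\'avila, del Pino and Wei \cite{DPW} produced this `reverse bubbling' without symmetry, at any finite set of points. All these solutions are smooth outside a closed null set, and to our knowledge it has not been decided whether every weak solution is. In three dimensions partial regularity is ruled out by Rivi\`ere's everywhere discontinuous harmonic maps \cite{riviere_acta}, but on a surface the theory of \eqref{riv} excludes any example of that kind.

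We show that regularity can nevertheless fail completely. Our target is
\[
N=B\times S^5\times S^5,\qquad B=\T\times(\R/2\pi\Z),
\]
with a metric close to
\[
g_*=(2+\cos s)|dx|^2+ds^2+h_1+h_2,
\]
where $(x,s)\in B$ and $h_1,h_2$ are the round metrics on the two spheres. We call $u$ \emph{discontinuous} at a point if its essential oscillation over small space-time balls about that point does not tend to zero. The \emph{singular set} $\sing(u)$ is the complement of the largest open set on which $u$ is smooth.

\begin{theorem}[Everywhere discontinuous flows]\label{main}
Let $\Phi:[0,\infty)\to[0,\infty)$ be any increasing function. Every $C^\infty$ neighbourhood of $g_*$ contains a smooth metric $g$ for which there is a weak solution $u:\T\times[0,\infty)\to(N,g)$ of \eqref{flow}, with smooth initial data, such that
\begin{enumerate}
\item $u$ is discontinuous at every point of $\T\times[0,\infty)$;
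\item $u(t)\in C^\infty(\T,N)$ for all $t$ outside a set of Hausdorff dimension zero;
\item $\partial_tu\in L^2(\T\times(0,\infty))$, and $\Phi(E(u(\cdot)))\in L^1_{loc}([0,\infty))$.
\end{enumerate}
\end{theorem}

The third statement allows the energy to be as integrable as we please, short of being bounded. For bounded energy we can say exactly how large the singular set may be.

\begin{theorem}[Bounded energy]\label{bounded}
For a relatively closed set $S\subset\T\times(0,\infty)$, the following are equivalent.
\begin{enumerate}
\item There is a weak solution $u$ on $\T\times(0,\infty)$, into some closed Riemannian manifold, with bounded energy and $S\subset\sing(u)$.
\item The projection of $S$ to the time axis is nowhere dense.
\end{enumerate}
When they hold, the target can be taken as in Theorem \ref{main}, and $u$ can be chosen with smooth initial data, discontinuous at every point of $S$, and with only isolated singular points in $(\T\times(0,\infty))\setminus S$.
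\end{theorem}

The implication from 1 to 2 is a short consequence of \cite{ST} and \cite{struwe}; the new part is the converse. Applying it to $S=\T\times K$, where $K$ is the complement of a dense open set of small measure, we obtain:

\begin{cor}
For every $\delta>0$ there is a weak solution of bounded energy, with smooth initial data, whose points of continuity in $\T\times(0,\infty)$ form a set of Lebesgue measure less than $\delta$.
\end{cor}

\begin{remark}
The metric $g$ is built together with the flow, and the construction depends on its being smooth rather than real analytic. We do not decide whether such flows exist for analytic targets, or for the round $S^2$. We have not tried to minimise the dimension of $N$.
\end{remark}

Both theorems come from repeating one operation, which adds to a given flow a bubble that appears and then disappears inside a prescribed open set. The starting point is the smooth solution
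\[
u_*(x,t)=(x,\,2\arctan e^t,\,o,\,o),\qquad (x,t)\in\T\times\R,
\]
for the metric $g_*$, where $o\in S^5$ is fixed. (For maps of this form the flow reduces to $\dot s=\sin s$.) Because the metric will vary, we measure norms of maps using one fixed embedding $N\subset\R^6\times\R^6\times\R^6$, in which $B$ is a product of three circles and the spheres are unit spheres.

\begin{theorem}[Insertion of a bubble]\label{insert}
There is a class of `admissible' pairs $(g,u)$, containing $(g_*,u_*)$, each consisting of a smooth metric on $N$ and a weak solution $u:\T\times\R\to(N,g)$ with finite singular set, with the following property. Given an admissible pair $(g_0,u_0)$, a nonempty open set $O\subset\T\times\R$, an integer $k_0$ and $\delta>0$, there is an admissible pair $(g,u)$ such that
\begin{enumerate}
\item $\|g-g_0\|_{C^{k_0}(N)}\le\delta$, and $u=u_0$ outside a compact subset of $O$;
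\item at every time,
\[
\|u-u_0\|_{L^2(\T)}+\|\partial_t(u-u_0)\|_{L^2(\T)}\le\delta,\qquad \|\nabla(u-u_0)\|_{L^2(\T)}\le12;
\]
\item there are nonempty open sets $O^+,O^-\subset O$ with $|u(P)-u(P')|\ge1$ for all $P\in O^+$ and $P'\in O^-$.
\end{enumerate}
\end{theorem}

Several ingredients have precedents. Inserting singularities one pair at a time until they are dense is the scheme of \cite{riviere_acta}. Smooth warped targets were used to build counterexamples by White \cite{white} and Topping \cite{topping_winding}, and Simon \cite{simon} adjusted a smooth metric to prescribe the singular set of a minimal hypersurface. The closest construction is that of Jiang, Li and Yu \cite{JLY} for stationary harmonic maps. They use a bubble whose scale vanishes on a closed set, and they correct the metric along a graph by way of the stress tensor, as we do in Section \ref{newmetric}. Expansions about a bubble of the flow, and their solvability conditions, appear in \cite{BHK} and \cite{DPW}.

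The difficulty here is that a short-lived bubble must be inserted near an \emph{arbitrary} point, even one inside earlier bubbles. As \cite{DPW} makes explicit, the gradient of the background flow drives a newly created bubble to grow. We remove this force by choosing the bubble orthogonal to the background. It then tends to tilt, and we hold it in place with a small bump in the metric, which we call a pin. Each pin destroys harmonic spheres that will be needed later. This is the reason for having two sphere factors: we place the pins so that, at every point, at least one factor remains usable. Finally, we let the scale of the bubble vanish to infinite order at both ends of its life, so that a formal expansion leaves an error which the metric can absorb.

Section \ref{prelim} defines admissible pairs, and Section \ref{proof_insert} proves Theorem \ref{insert}. In Section \ref{proof_main} we iterate it to obtain Theorem \ref{main} and the existence part of Theorem \ref{bounded}. The remaining part of Theorem \ref{bounded} is in Section \ref{proof_converse}. The standard results that we quote are stated in an appendix.

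\section{Preliminaries}\label{prelim}

We first record how the equation depends on the target metric, and then describe the structure that survives each insertion. Throughout, $\nabla$ is the spatial gradient and $D$ the space-time derivative. Repeated Greek indices are summed over $1,2$, and $\partial_3=\partial_t$. Points of $N$ are written $(b,v,w)$.

\subsection{Dependence on the metric}\label{dependence}

A map $u\in W^{1,2}_{loc}$ is a weak solution for $g$ if and only if
\begin{equation}\label{weak}
\int g(\partial_tu,X(u))\varphi+g(\partial_\alpha u,X(u))\partial_\alpha\varphi+g(\partial_\alpha u,\nabla^g_{\partial_\alpha u}X)\varphi=0
\end{equation}
for every smooth vector field $X$ on $N$ and every test function $\varphi$. In one direction, test \eqref{flow} with $\varphi X(u)\in W^{1,2}\cap L^\infty$. In the other, let $X$ be the tangential part of a constant vector in an isometric embedding.

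Two facts follow from \eqref{weak}. First, if $u_k$ is a weak solution for $g_k$, with $g_k\to g$ in $C^1$ and $u_k\to u$ strongly in $W^{1,2}_{loc}$, then $u$ is a weak solution for $g$. Second, a $W^{1,2}_{loc}$ map which is a smooth solution outside a finite set is a weak solution, because points have zero capacity.

For a smooth map $u$ with tension field $\tau_g(u)$, we measure the error in the equation by the covector $\cE_g=g(\partial_tu-\tau_g(u),\cdot)$. In coordinates on $N$,
\begin{equation}\label{error}
(\cE_g)_k=g_{kj}(u)\partial_tu^j-\partial_\alpha\big(g_{kj}(u)\partial_\alpha u^j\big)+\tfrac12(\partial_kg_{ij})(u)\,\partial_\alpha u^i\partial_\alpha u^j,
\end{equation}
which is linear in $g$. Its tangential components depend only on $G=u^*g$:
\begin{equation}\label{tangential}
\cE_g(\partial_au)=G_{a3}-\partial_\alpha G_{a\alpha}+\tfrac12\partial_aG_{\alpha\alpha},\qquad a=1,2,3.
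\end{equation}

\subsection{Admissible pairs}

For unit vectors $v,c\in\R^6$, the quantity $|v\wedge c|$ is the distance from $c$ to the line $\R v$, and it defines a metric on $\R P^5$. For $c=(c^1,c^2)\in S^5\times S^5$ we define the \emph{box}
\[
\cD(c,R)=\{(v,w)\in S^5\times S^5:\ |v\wedge c^1|\le R,\ |w\wedge c^2|\le R\}.
\]

\begin{definition}\label{admissible}
A pair $(g,u)$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item The metric has the form
\[
g=e^V\gamma+(1+\ell_1)h_1+(1+\ell_2)h_2,
\]
where $\gamma$ is a smooth metric on $B$, and $V,\ell_1,\ell_2\in C^\infty(N)$ satisfy $\ell_i\ge0$ and $|dV|_{g_*}<\frac1{20}$.
\item There are finitely many pairwise disjoint boxes $\cD(c_j,R_j)$, $1\le j\le j_0$, with $R_j\le\frac1{10}$, each assigned a type $1$ or $2$. The support of $\ell_i$ lies in the union of the sets $B\times\cD(c_j,4^{-j}R_j)$ over the boxes of type $i$.
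\item The map $u=(b,v,w):\T\times\R\to N$ is a weak solution for $g$ with finite singular set. Its component $b$ is a homeomorphism onto $\T\times(0,\pi)\subset B$, and is a local diffeomorphism away from $\sing(u)$.
\end{enumerate}
\end{definition}

The pair $(g_*,u_*)$ is admissible, with no boxes. The second condition is designed to give the next lemma, however many boxes there are.

\begin{lemma}\label{avoid}
Let $(g,u)$ be admissible and $(p,q)\in S^5\times S^5$. After possibly exchanging the two sphere factors, there is a unit vector $\nu\perp p$ such that $\ell_1$ vanishes on a neighbourhood of $B\times(S^5\cap\nu^\perp)\times\{q\}$.
\end{lemma}

\begin{proof}
At most one box contains $(p,q)$, so we may suppose that no box of type $1$ does. Consider a box $\cD(c_j,R_j)$ of type $1$. If $|q\wedge c_j^2|>R_j$, it misses $S^5\times\{q\}$. Otherwise $|p\wedge c_j^1|>R_j$, that is, the projection of $c_j^1$ to $p^\perp$ has length greater than $R_j$.

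Choose $\nu$ uniformly at random in the unit sphere $S^4\subset p^\perp$. A coordinate on $S^4$ has density $\frac34(1-s^2)$, so for a box of the second kind the probability that $|\nu\cdot c_j^1|\le4^{-j}R_j$ is at most $\frac32\,4^{-j}$. These numbers sum to at most $\frac12$. Hence some $\nu$ satisfies $|\nu\cdot c_j^1|>4^{-j}R_j$ for all such boxes. Every unit vector $v\perp\nu$ then has $|v\wedge c_j^1|\ge|\nu\cdot c_j^1|>4^{-j}R_j$.
\end{proof}

\section{Proof of the insertion result, Theorem \ref{insert}}\label{proof_insert}

Fix an admissible pair $(g_0,u_0)$, with $u_0=(b_0,v_0,w_0)$ and with $\gamma,V,\ell_1,\ell_2$ as in Definition \ref{admissible}. We change the metric twice. The first change, of size $\kappa$, creates a suitable family of harmonic spheres. The second is made once $\kappa$ is fixed, and is controlled by the size $\ep$ of the bubble.

\subsection{Pinning a family of spheres}

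After shrinking $O$, we may assume that it is a small ball on which $u_0$ is smooth, and on which the triples $(v_0,\partial_1v_0,\partial_2v_0)$ and $(w_0,\partial_1w_0,\partial_2w_0)$ have constant rank. Choose the spatial origin so that its centre is $(0,t_*)$. Apply Lemma \ref{avoid} at $(v_0,w_0)(0,t_*)$, exchanging the factors if necessary, to obtain $\nu$.

Write $p(t)=v_0(0,t)$. Because the rank is constant and the ambient dimension is six, for $t$ near $t_*$ there are smooth orthonormal vectors $e_1(t),e_2(t)\in\R^6$ with
\begin{equation}\label{orth}
e_1(t),e_2(t)\ \perp\ p(t),\ \partial_1v_0(0,t),\ \partial_2v_0(0,t)
\end{equation}
and $e_1(t_*),e_2(t_*)\perp\nu$. For $y\in\R^2\cup\{\infty\}=S^2$ put
\[
W_t(y)=\frac{2y^1e_1+2y^2e_2+(|y|^2-1)p}{1+|y|^2},\qquad \omega_t(y)=\big(b_0(0,t),W_t(y),w_0(0,t)\big).
\]
Then $\omega_t(\infty)=u_0(0,t)$, and for $t$ near $t_*$ the function $\ell_1$ vanishes near the image of $\omega_t$. Let $\pi_t$ be the orthogonal projection of $\R^6$ onto the complement of the span of $e_1(t),e_2(t),p(t)$.

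The image of $W_{t_*}(S^2)\times\{w_0(0,t_*)\}$ in $\R P^5\times\R P^5$ is connected and has diameter $1$. It cannot be covered by finitely many disjoint closed sets of diameter at most $\frac15$. We can therefore choose a point $c$ of this sphere which lies in none of the boxes and differs from $(v_0,w_0)(0,t_*)$. Add a new box $\cD(c,R)$ of type $1$, with $R\le\frac1{10}$ so small that it is disjoint from the old ones.

From now on we use $b_0^{-1}$ as a chart on $b_0(O)\subset B$, so that $b_0(x,t)=(x,t)$. In this chart let
\[
T(x,t)=t+x^\alpha\,\frac{\gamma_{\alpha3}(0,t)}{\gamma_{33}(0,t)}.
\]
On the axis $x=0$ we have
\begin{equation}\label{gradT}
T=t\qquad\text{and}\qquad \gamma^{-1}dT\ \text{ is parallel to }\ \partial_3 .
\end{equation}

The point $(b_0(0,t_*),c)$ is not in the closure of the image of $u_0$, since $b_0$ is a homeomorphism onto an open set and $u_0$ is continuous at $(0,t_*)$. Choose a smooth $\chi:N\to[0,1]$ which is positive at this point. We take its support so small that it avoids that closure, lies in $B\times\cD(c,4^{-j_0-1}R)$, and lies in the open set where $\pi_{T(b)}$ is defined. The pin is the function
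\[
\ell(b,v,w)=\kappa\,\chi(b,v,w)\,|\pi_{T(b)}v|^2,
\]
and we set $\hat g=g_0+\ell\,h_1$. Fix $\kappa\in(0,1)$ with $\|\hat g-g_0\|_{C^{k_0}}\le\delta/2$. The pair $(\hat g,u_0)$ is admissible.

Next fix a compact interval $I$ about $t_*$, so short that all of the above holds on $I$ and $\chi\circ\omega_t\not\equiv0$ for $t\in I$. Fix also $r_0\le\frac12$. We take $I$ and $r_0$ small enough that the cylinder $O'=\{|x|<2r_0\}\times\operatorname{int}I$ has closure in $O$, that $w_0(\overline{O'})$ lies in one chart of $S^5$, and that $|v_0(x,t)-p(t)|\le\frac14$ on $O'$.

To be able to add maps, we work in $N\times\R$ with the product metric $\bar g=\hat g+d\rho^2$. Identify the product of the first sphere and $\R$ with $\R^6\setminus\{0\}$ by $(v,\rho)\mapsto e^\rho v$. Together with the charts for $b$ and $w$, this identifies an open subset of $N\times\R$ with an open set $\mathcal U\subset\R^3\times\R^6\times\R^5$. There the tension field is
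\[
\tau(u)=\Delta u+\Gamma(u)(\nabla u,\nabla u),
\]
with $\Gamma$ the Christoffel symbols of $\bar g$. We regard $u_0|_{O'}$ and $\omega_t$ as maps into $\mathcal U$ with $\rho=0$. The projection $\Pi:\mathcal U\to N$ is totally geodesic, so $\tau_{\hat g}(\Pi\circ u)=d\Pi\,\tau(u)$.

Let $\mathcal K\subset\mathcal U$ be the product of $\overline{O'}$, the shell $\{\frac12\le|v|\le2\}$ and a compact neighbourhood of $w_0(\overline{O'})$. We cut $\Gamma$ off outside a neighbourhood of $\mathcal K$, so that it is smooth and compactly supported in $\R^{14}$. The map that we finally construct will take values in $\mathcal K$.

\begin{lemma}\label{jacobi}
For $t\in I$, the map $\omega_t:S^2\to(N\times\R,\bar g)$ is harmonic. The Jacobi fields along it which vanish at $\infty$ form the space
\[
\cZ_1=\operatorname{span}\{\partial_1\omega_t,\ \partial_2\omega_t,\ y^\alpha\partial_\alpha\omega_t,\ y^1\partial_2\omega_t-y^2\partial_1\omega_t\}.
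\]
\end{lemma}

\begin{proof}
Along $\omega_t$ the components $b,w,\rho$ are constant, and $\ell$ and $d\ell$ vanish. The first variation of the energy is therefore that of $W_t$ in the round sphere, which is zero.

Write a variation field as $U=(\beta,X+\phi,\varsigma,\rho)$. The four entries are its components along $B$, the first sphere, the second sphere and $\R$. Here $X$ is tangent to $W_t(S^2)$ and $\phi$ takes values in the image of $\pi_t$. Differentiating $\pi_tW_t=0$ in $t$ shows that the derivative of $\pi_{T(b)}v$ in the direction $U$ is $\phi-dT(\beta)\psi$, where $\psi=\pi_t\partial_tW_t$. The components of $\psi$ are first spherical harmonics. By Appendix \ref{secondvar}, the second variation, computed on the unit sphere, is
\begin{equation}\label{Q}
\begin{aligned}
Q(U)=Q_0(X)&+\int_{S^2}e^{V(\omega_t)}\gamma(\nabla\beta,\nabla\beta)+(1+\ell_2(\omega_t))|\nabla\varsigma|^2+|\nabla\rho|^2\\
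&+\int_{S^2}|\nabla\phi|^2-2|\phi|^2+2\kappa\chi(\omega_t)\,|\phi-dT(\beta)\psi|^2,
\end{aligned}
\end{equation}
where $\gamma$ and $dT$ are evaluated at the single point $(0,t)$.

Suppose $U$ is a Jacobi field. Split it as $U_++U_-$, where the only nonzero entry of $U_-$ is the mean value of $\phi$. Since $\kappa\chi<1$, we have $Q(U_-)<0$ unless $U_-=0$. Since the first nonzero eigenvalue of $S^2$ is $2$, we have $Q(U_+)\ge0$. But $U$ lies in the kernel of $Q$, so $Q(U_+)=Q(U-U_-)=Q(U_-)$. Hence $U_-=0$ and $Q(U_+)=0$.

It follows that $\beta,\varsigma,\rho$ are constant, $X$ is conformal, $\phi$ is a first spherical harmonic, and $\phi=dT(\beta)\psi$ on an open set and hence everywhere. If $U(\infty)=0$, then $\beta,\varsigma,\rho$ and $\phi$ all vanish, and $X$ is a conformal field vanishing at $\infty$. Thus $U\in\cZ_1$. Conversely, the elements of $\cZ_1$ are Jacobi fields by conformal invariance.
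\end{proof}

\subsection{The linearised equation}

The bubble will exist during an interval $J=(t_-,t_+)$ whose closure lies in the interior of $I$. Put $d(t)=(t-t_-)(t_+-t)$ and $\jy=(1+|y|^2)^{1/2}$. Call a smooth function on $J$ \emph{tempered} if each of its derivatives is $O(d^{-n})$ for some $n$. Let $\cA^\mu$ be the space of smooth functions $F$ on $\R^2\times J$ such that, for all $j,l$, there are $C,n$ with
\begin{equation}\label{classA}
|\nabla_y^j\partial_t^lF|\le Cd^{-n}\jy^{\mu-j}.
\end{equation}

The linearisation of $\tau$ at $\omega_t$, on $\R^2$, is the Jacobi operator
\[
L_tU=\Delta U+2\Gamma(\omega_t)(\nabla\omega_t,\nabla U)+U^i(\partial_i\Gamma)(\omega_t)(\nabla\omega_t,\nabla\omega_t).
\]
It is symmetric for the pairing $\langle F,Z\rangle=\int_{\R^2}\bar g_{\omega_t}(F,Z)\,dy$. Set $\cZ_2=\operatorname{span}\{\partial_1\omega_t,\partial_2\omega_t\}$, and $\cZ_k=\{0\}$ for $k\ge3$. For every $k\ge1$, the space $\cZ_k$ consists of those elements of $\cZ_1$ which are $O(\jy^{-k+1/2})$, and these are in fact $O(\jy^{-k})$.

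\begin{lemma}\label{linear}
Let $k\ge1$, and suppose that $F\in\cA^{k-5/2}$ satisfies $\langle F,Z\rangle=0$ for all $Z\in\cZ_k$ and $t\in J$. Then $L_tU=F$ has a solution $U\in\cA^{k-1/2}$. If $F$ satisfies all the bounds \eqref{classA} with $n=0$, then so does $U$.
\end{lemma}

\begin{proof}
Let $\mu=k-\frac12$, and take the weighted spaces $\mathcal X=C^{2,1/2}_\mu$ and $\mathcal Y=C^{0,1/2}_{\mu-2}$ of Appendix \ref{weighted}. The map $\Delta:\mathcal X\to\mathcal Y$ is onto, with finite-dimensional kernel. Since $\nabla^j\omega_t=O(\jy^{-1-j})$ for $j\ge1$, the operator $L_t-\Delta$ is bounded from $\mathcal X$ to $C^{1,1/2}_{\mu-3}$. That space embeds compactly in $\mathcal Y$ and lies in the closure of $C_c^\infty$ in $\mathcal Y$. In particular $L_t$ is Fredholm.

We claim that the annihilator of its range is $\{\langle\cdot,Z\rangle:Z\in\cZ_k\}$. These functionals are bounded on $\mathcal Y$. They annihilate the range because the boundary terms in Green's formula on $\{|y|\le R\}$ are $O(R^{-1/2})$.

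Conversely, let $\Lambda\in\mathcal Y^*$ annihilate the range. By elliptic regularity, its restriction to $C_c^\infty$ is $\langle\cdot,Z\rangle$ for a smooth solution of $L_tZ=0$. On a fixed annulus, the functions $R^\mu Z(R\,\cdot)$, $R\ge1$, are bounded as functionals on test functions with the $C^{0,1/2}$ norm. They solve elliptic systems with uniformly smooth coefficients, so interior estimates give $|Z|+\jy|\nabla Z|\le C\jy^{-\mu}$. Thus $Z$ has finite energy and extends across $\infty$ to a Jacobi field vanishing there. Lemma \ref{jacobi} and the decay rate give $Z\in\cZ_k$. The functional $\Lambda-\langle\cdot,Z\rangle$ vanishes on the range of $L_t$. It vanishes on $C_c^\infty$, and hence on the range of $L_t-\Delta$. So it vanishes on $\Delta\mathcal X=\mathcal Y$, which proves the claim.

Let $Z_{i,t}$ be the basis of $\cZ_k$ displayed above, and let $\zeta_0\ge0$ be a nonzero function in $C_c^\infty(\R^2)$. The matrix $\langle\zeta_0Z_{i,t},Z_{j,t}\rangle$ is positive definite, so
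\[
(U,a)\mapsto L_tU+\sum_ia_i\zeta_0Z_{i,t}
\]
is a smooth family, over $t\in I$, of surjective Fredholm operators. It has smooth families of right inverses locally in $t$, and a partition of unity gives one over all of $I$. Apply this right inverse to $F$. The orthogonality hypothesis forces $a=0$, and we obtain a solution with $\|\partial_t^lU\|_{\mathcal X}\le C\sum_{i\le l}\|\partial_t^iF\|_{\mathcal Y}$. To bound the higher $y$-derivatives, differentiate the equation in $t$ and apply Schauder estimates on balls of radius $\jy/2$.
\end{proof}

\subsection{An approximate solution}

For $\ep\in(0,\frac12]$, the scale of the bubble is
\[
\lambda(t)=\ep\,e^{-1/d(t)}\quad\text{for }t\in J,\qquad \lambda(t)=0\quad\text{otherwise}.
\]
The function $\theta=\dot\lambda/\lambda$ is tempered and does not depend on $\ep$. From now on, all constants are independent of $\ep$. Note that $d^{-n}\lambda^{1/4}\le C_n$ for every $n$.

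Write $r=(|x|^2+\lambda^2)^{1/2}$. Let $\cS^a$ denote the families, indexed by $\ep$, of smooth functions on $\{|x|\le r_0\}\times J$ with
\[
|D^jF|\le C_j\,\lambda^{1/4}r^{a-j}\qquad\text{for all }j\ge0.
\]
The centre of the bubble will move with velocity $\lambda m$, for a tempered function $m:J\to\R^2$ still to be chosen. In a frame moving with it, the error in the flow is
\[
\cR(u)=\tau(u)-\partial_tu+\lambda m\cdot\nabla u.
\]

\begin{lemma}\label{formal}
Let $U_0=\omega_t-\omega_t(\infty)$. There are a tempered $m$ and functions $U_k\in\cA^{k-1/2}$, $k\ge1$, all independent of $\ep$, such that for every $K\ge2$ the map
\[
u^{(K)}(x,t)=u_0(x,t)+\sum_{k=0}^K\lambda^kU_k(x/\lambda,t)
\]
satisfies $\cR(u^{(K)})\in\cS^{K-3/2}$. Moreover $\nabla_yU_1$ is bounded on $\R^2\times J$, and
\begin{equation}\label{U1}
L_t(Y+U_1)=0,\qquad\text{where } Y=y^\alpha\partial_\alpha u_0(0,t).
\end{equation}
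\end{lemma}

\begin{proof}
We treat the scale as an independent variable $\sigma$. Let $\cB^\mu$ be the space of smooth functions $f(y,t,\sigma)$, defined for $t\in J$, $0\le\sigma\le1$ and $\sigma|y|\le r_0$, such that for all $i,j,l$ there are $C,n$ with
\[
|\partial_\sigma^i\nabla_y^j\partial_t^lf|\le Cd^{-n}\jy^{\mu+i-j}.
\]
The product and chain rules give the following.
\begin{itemize}
\item $\cB^\mu\cB^{\mu'}\subset\cB^{\mu+\mu'}$, $\cA^\mu\subset\cB^\mu$, $\sigma\in\cB^{-1}$ and $y\in\cB^1$.
\item $\nabla_y$ lowers $\mu$ by one, while $\partial_t$, $\sigma\partial_\sigma$ and $y\cdot\nabla_y$ preserve it.
\item $\cB^0$ is preserved by composition with bounded smooth functions whose derivatives are all bounded.
\item If $f\in\cB^\mu$, its $k$th Taylor coefficient at $\sigma=0$ lies in $\cA^{\mu+k}$. If the coefficients up to order $K$ vanish, then $f\in\sigma^{K+1}\cB^{\mu+K+1}$.
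\end{itemize}
Under the substitution $y=x/\lambda$, $\sigma=\lambda(t)$, the derivative $\nabla_x$ becomes $\sigma^{-1}\nabla_y$, the derivative $\partial_t$ becomes $\partial_t+\theta(\sigma\partial_\sigma-y\cdot\nabla_y)$, and $\sigma\jy=r$. So for $f\in\cB^{k-1/2}$,
\begin{equation}\label{convert}
\big|\nabla_x^j\partial_t^l\big(\lambda^kf(x/\lambda,t,\lambda)\big)\big|\le Cd^{-n}\lambda^{1/2}r^{k-1/2-j}\le C\lambda^{1/4}r^{k-1/2-j}.
\end{equation}
The same substitution turns $\lambda^2\cR$ into
\[
\mathcal F[f]=\Delta_yf+\Gamma(f)(\nabla_yf,\nabla_yf)-\sigma^2\big(\partial_t+\theta\sigma\partial_\sigma-\theta y\cdot\nabla_y-m\cdot\nabla_y\big)f.
\]

Let $f_*=u_0(\sigma y,t)\in\cB^0$. Since $u_0$ solves the flow, $\mathcal F[f_*]=\sigma^2m\cdot\nabla_yf_*\in\cB^{-3}$. We have $U_0\in\cA^{-1}\subset\cA^{-1/2}$. Given any $U_k\in\cA^{k-1/2}$, put $f_K=f_*+\sum_{k\le K}\sigma^kU_k$. Then $f_K-f_*$ and $\Gamma(f_K)-\Gamma(f_*)$ lie in $\cB^{-1/2}$, and therefore
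\begin{equation}\label{Fclass}
\mathcal F[f_K]\in\cB^{-5/2}
\end{equation}
for every tempered $m$.

We now make the Taylor coefficients of $\mathcal F[f_K]$ vanish one at a time. The coefficient of $\sigma^0$ is $\tau(\omega_t)=0$. For $k\ge1$, adding $\sigma^kU_k$ to $f_{k-1}$ leaves the lower coefficients unchanged and adds $L_tU_k$ to the $k$th. We must therefore solve
\[
L_tU_k=-F_k,
\]
where $F_k$ is the $k$th coefficient of $\mathcal F[f_{k-1}]$. By \eqref{Fclass} we have $F_k\in\cA^{k-5/2}$, so only the orthogonality conditions of Lemma \ref{linear} need to be checked.

For $k=1$ we have $F_1=L_tY$, which involves neither $m$ nor negative powers of $d$. For $Z\in\cZ_1$, Green's formula gives
\[
\langle L_tY,Z\rangle=\lim_{R\to\infty}\int_{|y|=R}\bar g(\nabla^{\bar g}_{\mathbf n}Y,Z)-\bar g(Y,\nabla^{\bar g}_{\mathbf n}Z),
\]
with $\mathbf n$ the outward normal. On this circle $Y=O(R)$, $Z=O(R^{-1})$ and $\nabla\omega_t=O(R^{-2})$. At the cost of $O(R^{-2})$ in the integrand, we may freeze $\bar g$ at $\omega_t(\infty)$, replace covariant derivatives by ordinary ones, and replace $Z$ by its component in the span of $e_1,e_2$. What remains is zero by \eqref{orth}. So the limit vanishes, and Lemma \ref{linear} gives $U_1$, satisfying \eqref{U1} and with bounded gradient.

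For $k=2$ we have $F_2=F_2'+m^\alpha\partial_\alpha\omega_t$, where $F_2'\in\cA^{-1/2}$ does not involve $m$. Since $\langle\partial_\alpha\omega_t,\partial_\beta\omega_t\rangle=4\pi\delta_{\alpha\beta}$, the conditions hold for the tempered function
\[
m^\alpha=-\frac1{4\pi}\langle F_2',\partial_\alpha\omega_t\rangle.
\]
For $k\ge3$ there are no conditions.

With these choices, $\sigma^{-2}\mathcal F[f_K]\in\sigma^{K-1}\cB^{K-3/2}$. Now \eqref{convert}, with $k=K-1$, gives $\cR(u^{(K)})\in\cS^{K-3/2}$.
\end{proof}

We sum the series by Borel's method. In what follows, $U_k$ is evaluated at $(x/\lambda,t)$. Let $\zeta$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Since $|D^jr|\le C_jr^{1-j}$, we have $|D^j\zeta(r/r_k)|\le C_jr^{-j}$ uniformly in $r_k>0$. By \eqref{convert}, $\lambda^kU_k\in\cS^{k-1/2}$. For $k\ge2$ we can therefore choose $r_k\downarrow0$, independent of $\ep$, such that
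\[
\big|D^j\big(\zeta(r/r_k)\lambda^kU_k\big)\big|\le2^{-k}\lambda^{1/4}r^{k-1-j}\qquad\text{for }j\le k.
\]
Take $\eta\in C_c^\infty(\{|x|<r_0\},[0,1])$ equal to $1$ near the origin, and define
\[
\tilde u=u_0+\eta\Big(U_0+\lambda U_1+\sum_{k\ge2}\zeta(r/r_k)\lambda^kU_k\Big).
\]

\begin{lemma}\label{borel}
For all $j\ge0$, $K\ge1$ and $a\in\R$,
\[
|D^j\tilde u|\le C_jr^{-j},\qquad \tilde u-u^{(K)}\in\cS^K,\qquad \cR(\tilde u)\in\cS^a .
\]
\end{lemma}

\begin{proof}
Each of the finitely many terms with $k\le K$ has been altered only where $r$ is bounded below, so the alteration lies in every $\cS^a$. The sum of the other terms lies in $\cS^K$ by the choice of $r_k$. This proves the second statement.

From the formula for $W_t$ we have $|\nabla_x^j\partial_t^lU_0|\le Cd^{-n}\lambda r^{-1-j}$, with $n=0$ when $l=0$. In all cases this is at most $Cr^{-j-l}$. The terms with $k\ge1$ lie in $\cS^{1/2}$. This proves the first statement, and the same bounds for each $u^{(K)}$.

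These bounds and the product rule give $\cR(\tilde u)-\cR(u^{(K)})\in\cS^{K-2}$. By Lemma \ref{formal}, $\cR(\tilde u)\in\cS^{K-2}$ for every $K\ge2$.
\end{proof}

\subsection{The new map}

We have $\tilde u=u_0+\eta U_0+O(\ep^{1/4})$, and the only nonzero component of $U_0$ is $W_t-p$. Where $\eta=1$, the $v$-component of $u_0+\eta U_0$ is $W_t+(v_0-p)$, which lies within $\frac14$ of the unit sphere. Elsewhere $U_0=O(\ep)$. So $\tilde u$ takes values in $\mathcal K$ for small $\ep$.

Define $\bar u=\Pi\circ\tilde u$ on $\{|x|\le r_0\}\times J$, and $\bar u=u_0$ elsewhere. Away from $x=0$, all derivatives of $\tilde u-u_0$ are $O(\lambda^{1/4})$. Hence $\bar u$ is smooth on $O'$ except at the two points $(0,t_\pm)$.

It remains to leave the moving frame. The function $\xi(t)=\int_{t_-}^t\lambda m$, with the integrand extended by zero, is $\ep$ times a fixed smooth function on $\R$. Choose an open set $O''\subset\subset O'$ containing $\{|x|\le r_0\}\times\bar J$, and a function $\eta_1\in C_c^\infty(O')$ equal to $1$ near $\overline{O''}$. Set
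\[
\Theta(x,t)=(x-\eta_1(x,t)\xi(t),\,t),\qquad u=(b,v,w)=\bar u\circ\Theta .
\]
For small $\ep$, the map $\Theta$ is a diffeomorphism, and it is $O(\ep)$-close to the identity in every $C^j$. On $\Theta^{-1}(O'')$ it is translation by $-\xi(t)$, so there
\begin{equation}\label{moving}
\tau_{\hat g}(u)-\partial_tu=\big(\tau_{\hat g}(\bar u)-\partial_t\bar u+\lambda m\cdot\nabla\bar u\big)\circ\Theta .
\end{equation}

By construction $u=u_0$ outside a compact subset of $O'$. To prove part 2 of Theorem \ref{insert}, note that \eqref{convert} and Lemma \ref{borel} give
\[
|\tilde u-u_0|+|\partial_t(\tilde u-u_0)|+|\nabla(\tilde u-u_0)-\eta\nabla_xU_0|\le C\ep^{1/4}|x|^{-1/2}.
\]
Also $\|\nabla_xU_0\|_{L^2(\R^2)}=\sqrt{8\pi}$, and on $\mathcal K$ the derivative of $v\mapsto v/|v|$ has norm at most $2$. Composing with $\Pi$ and $\Theta$, we find that $u-u_0$ and $\partial_t(u-u_0)$ tend to zero in $L^2(\T)$ as $\ep\to0$, uniformly in $t$, and that
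\[
\|\nabla(u-u_0)\|_{L^2(\T)}\le2\sqrt{8\pi}+o(1)\le12 .
\]

For part 3, the $v$-component of $\bar u(0,t)$ is $-p(t)+O(\lambda^{1/4})$ for $t\in J$, and is $p(t)$ for $t\notin\bar J$. Take $O^\pm$ to be the preimages under $\Theta$ of small neighbourhoods of two points of the axis, close to $(0,t_-)$ and on opposite sides of it. The same observation shows that both points $\Theta^{-1}(0,t_\pm)$ are singular.

\begin{lemma}\label{base}
For small $\ep$, the map $b$ is a homeomorphism of $\T\times\R$ onto $\T\times(0,\pi)$, with $b(O')=b_0(O')$. On $O'\setminus\sing(u)$, both $Db$ and $(Db)^{-1}$ are bounded independently of $\ep$.
\end{lemma}

\begin{proof}
Let $\beta=(\beta^1,\beta^2,\beta^3)$ be the $B$-component of $U_1$. The $B$-component of $Y$ is $(y,0)$. The $B$-component of the Jacobi equation \eqref{U1} can be read off from \eqref{Q}. It says that
\[
\operatorname{div}\big(e^{V(\omega_t)}\nabla((y,0)+\beta)\big)
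\]
is a scalar multiple of $\gamma^{-1}dT$. By \eqref{gradT}, its first two components vanish, so
\[
\Delta\beta^\alpha=-\nabla(V\circ\omega_t)\cdot\nabla(y^\alpha+\beta^\alpha),\qquad\alpha=1,2 .
\]
Here $|\nabla(V\circ\omega_t)|\le\frac1{20}\cdot2\jy^{-2}$. As $\nabla\beta\to0$ at infinity, Liouville's theorem shows that $\nabla\beta^\alpha$ is the convolution of $\Delta\beta^\alpha$ with $y/(2\pi|y|^2)$. By rearrangement,
\[
\frac1{2\pi}\int_{\R^2}\frac{2\,dy'}{|y-y'|(1+|y'|^2)}\le\frac1{2\pi}\int_{\R^2}\frac{2\,dy'}{|y'|(1+|y'|^2)}=\pi .
\]
Therefore $\|\nabla\beta^\alpha\|_\infty\le\frac\pi{20}(1+\|\nabla\beta^\alpha\|_\infty)$, which gives $|\nabla\beta^\alpha|\le\frac15$. Lemma \ref{formal} also gives $|\nabla\beta^3|\le M$ for some $M\ge1$.

In our chart, the $B$-component of $\bar u$ is $\mathrm{id}+\Xi$, where $\Xi$ is continuous, supported in $\{|x|\le r_0\}\times\bar J$, and smooth except at two points. Since $U_0$ has no $B$-component, $\Xi-\eta\lambda\beta\in\cS^1$. With \eqref{convert} this gives, for $t\in J$,
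\[
\nabla\Xi=\eta\nabla_y\beta+O(\ep^{1/4}),\qquad\partial_t\Xi=O(\ep^{1/4}).
\]
In the norm $|x|+|t|/(6M)$ on $\R^3$, the Lipschitz constant of $\Xi$ is at most $\frac{\sqrt2}5+\frac16+O(\ep^{1/4})\le\frac34$. So $\mathrm{id}+\Xi$ is a uniformly bi-Lipschitz homeomorphism, equal to the identity outside a compact subset of $O'$. The lemma follows, because $b=b_0\circ(\mathrm{id}+\Xi)\circ\Theta$.
\end{proof}

\subsection{The new metric}\label{newmetric}

On $O'$ let $\varrho=(r+\operatorname{dist}(t,J))\circ\Theta$. This continuous function vanishes exactly at the two new singular points. Consider families $F$, indexed by $\ep$, of smooth functions on $\{\varrho>0\}$. Call $F$ \emph{moderate} if for each $j$ there are $C,n$ with $|D^jF|\le C\varrho^{-n}$. Call $F$ \emph{negligible} if it vanishes outside a fixed compact subset of $O'$ and
\[
|D^jF|\le C_{j,n}\,\ep^{1/4}\varrho^n\qquad\text{for all }j,n .
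\]
We apply these terms to vectors and covectors along $u$ through their components in $\R^{18}$. Derivatives of negligible families, and their products with moderate ones, are negligible.

By Lemmas \ref{borel} and \ref{base}, the map $u$, every fixed smooth function of $u$, and $(Db)^{-1}$ are moderate. So if $F$ is negligible, every derivative of $F\circ b^{-1}$ is $O(\ep^{1/4}(\varrho\circ b^{-1})^n)$ for all $n$. In particular, every derivative tends to zero at the two exceptional points. Thus
\begin{equation}\label{push}
\begin{gathered}
\text{if $F$ is negligible, then $F\circ b^{-1}$, extended by zero,}\\
\text{is smooth on $B$ and tends to zero in $C^\infty(B)$ as $\ep\to0$.}
\end{gathered}
\end{equation}

The error $\cE_{\hat g}$ of $u$ is negligible. On $\Theta^{-1}(O'')$ this follows from \eqref{moving}, since the bracket there equals $d\Pi\,\cR(\tilde u)$ on $\{|x|\le r_0\}\times J$, equals $\lambda m\cdot\nabla u_0$ for $|x|>r_0$, and vanishes for $t\notin J$. On the rest of $O'$, the function $\varrho$ is bounded below and $u=u_0\circ\Theta$, so the error is $O(\ep)$ in every $C^j$.

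We remove the tangential part of the error first. Put $\cE_a=\cE_{\hat g}(\partial_au)$, and define a negligible symmetric tensor $q$ on $O'$ by
\[
q_{\alpha\beta}=0,\qquad q_{\alpha3}=-\cE_\alpha,\qquad q_{33}=-\cE_3-\partial_\alpha\cE_\alpha .
\]
Let
\[
\gamma'=\gamma+b_*\big(e^{-V(u)}q\big),\qquad g'=\hat g+e^V(\gamma'-\gamma).
\]
By \eqref{push}, $\gamma'$ is a smooth metric on $B$ for small $\ep$. We have $u^*g'=u^*\hat g+q$, so \eqref{tangential} gives
\begin{equation}\label{tanzero}
\cE_{g'}(\partial_au)=0,\qquad a=1,2,3 .
\end{equation}
By \eqref{error}, $\cE_{g'}$ is still negligible.

The rest of the error is removed by changing $V$. Write $z(P)=(v(P),w(P))\in\R^{12}$. Let $f(P)\in T_{z(P)}(S^5\times S^5)$ be the vector which represents, for the Euclidean product, the restriction of $\cE_{g'}$ to that tangent space. The function
\[
\mathsf e=\tfrac12e^{V(u)}\gamma'(\partial_\alpha b,\partial_\alpha b)
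\]
is moderate, and it is bounded below by Lemma \ref{base}. Define $H$ on $N$ by
\[
H(b(P),z)=-\frac{f(P)\cdot(z-z(P))}{\mathsf e(P)}\qquad\text{for }\varrho(P)>0,\ z\in S^5\times S^5,
\]
and $H=0$ elsewhere. This is an affine function of $z$ with negligible coefficients. By \eqref{push}, it is smooth and tends to zero in $C^\infty(N)$. Our final metric is
\[
g=e^{V+H}\gamma'+(1+\ell_1+\ell)h_1+(1+\ell_2)h_2 .
\]

Since $H\circ u=0$, the tensor $g-g'=(e^H-1)e^V\gamma'$ vanishes along $u$, and \eqref{error} gives
\[
\cE_g=\cE_{g'}+\mathsf e\,dH .
\]
On vectors tangent to $S^5\times S^5$, the two terms cancel. On the vectors $\partial_au$ both terms vanish, by \eqref{tanzero} and $H\circ u=0$. These two kinds of vector span $TN$, because $Db$ is invertible. Hence $\cE_g=0$ on $\{\varrho>0\}$.

For $P\notin O'$, the injectivity of $b$ shows that $g=\hat g$ near $u(P)=u_0(P)$. So $u$ is a smooth solution for $g$ outside a finite set, and by Section \ref{dependence} it is a weak solution. For small $\ep$ we have $|d(V+H)|_{g_*}<\frac1{20}$ and $\|g-\hat g\|_{C^{k_0}}\le\delta/2$. Together with Lemma \ref{base} and the choice of the new box, this shows that $(g,u)$ is admissible and satisfies part 1. The proof of Theorem \ref{insert} is complete. \qed

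\section{Proof of the discontinuity results, Theorems \ref{main} and \ref{bounded}}\label{proof_main}

Let $S\subset\T\times(0,\infty)$ be nonempty and relatively closed. (If $S$ is empty, $u_*$ will do.) For Theorem \ref{main} we take $S=\T\times(0,\infty)$. Choose a sequence $P_k\in S$ which visits each point of a countable dense subset of $S$ infinitely often. Fix $k_0$ and $\delta\le1$ so that every smooth symmetric tensor $g$ with $\|g-g_*\|_{C^{k_0}}\le\delta$ is a metric in the given neighbourhood of $g_*$, with $g\le2g_*$. There is then a constant $C_1$ such that, for all these metrics and all $t$ and $k\ge0$,
\begin{equation}\label{energy}
\|\nabla(u-u_*)(t)\|_{L^2(\T)}\le12k\quad\Longrightarrow\quad E(u(t))\le C_1(1+k)^2 .
\end{equation}

Start from $(g_0,u_0)=(g_*,u_*)$. At step $k\ge1$, apply Theorem \ref{insert} to $(g_{k-1},u_{k-1})$, with parameters $k_0+k$ and $2^{-k}\delta$, in a ball $O_k\subset\T\times(0,\infty)$ lying within distance $1/k$ of $P_k$. This produces $(g_k,u_k)$ and sets $O_k^\pm\subset O_k$. We choose $O_k$ so small that its projection $I_k$ to the time axis satisfies
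\begin{equation}\label{small}
|I_k|\le4^{-k},\qquad |I_k|\,\Phi\big(C_1(1+k)^2\big)\le2^{-k},\qquad |I_k|\le2^{-k}\min_{j<k}|O_j^\pm| .
\end{equation}

The metrics $g_k$ converge in $C^\infty$ to a metric $g$ in the given neighbourhood. The difference $u_k-u_{k-1}$ is supported in $\T\times I_k$, so its $W^{1,2}(\T\times\R)$ norm is at most $13|I_k|^{1/2}\le13\cdot2^{-k}$. Hence $u_k-u_*$ converges in $W^{1,2}(\T\times\R)$. It also converges in $L^2(\T)$, uniformly in $t$. By Section \ref{dependence}, the limit $u$ of the $u_k$ is a weak solution for $g$. It agrees with $u_*$ for $t\le0$, so its initial data are smooth. Since $\partial_tu_*\in L^2(\T\times\R)$, the same is true of $\partial_tu$.

We have $u=u_j$ outside $\bigcup_{k>j}\T\times I_k$. By \eqref{small}, this union has at most half the measure of either of $O_j^\pm$. So $u=u_j$ on subsets of $O_j^+$ and $O_j^-$ of positive measure, and the essential oscillation of $u$ on $O_j$ is at least $1$. Every neighbourhood of a point of $\bar S$ contains some $O_j$. Thus $u$ is discontinuous at every point of $\bar S$. On the other hand, each point of $(\T\times(0,\infty))\setminus S$ has a neighbourhood meeting only finitely many $O_k$. There $u$ agrees with some $u_k$, and so has only finitely many singular points.

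Let $\mathcal T$ be the set of times which lie in infinitely many $I_k$. It has Hausdorff dimension zero, because $\sum|I_k|^a<\infty$ for every $a>0$. For $t\notin\mathcal T$ we have $u(t)=u_k(t)$, where $k$ is the last index with $t\in I_k$, or $k=0$ if there is none. This map is smooth unless $t$ is one of the countably many singular times of the $u_k$. By \eqref{energy}, its energy is at most $C_1(1+k)^2$. Therefore, for every $t_1>0$,
\[
\int_0^{t_1}\Phi(E(u(t)))\,dt\le t_1\Phi(C_1)+\sum_{k\ge1}|I_k|\,\Phi\big(C_1(1+k)^2\big)<\infty .
\]
This proves Theorem \ref{main}.

Now suppose that the projection $K$ of $S$ is nowhere dense. It is relatively closed in $(0,\infty)$, since $\T$ is compact. In this case we can require in addition that the closed intervals $\bar I_k$ be disjoint from $K$ and from each other. Indeed, the time of $P_k$ lies in $K$, so it has positive distance from $\bar I_1,\dots,\bar I_{k-1}$, and there are intervals disjoint from $K$ arbitrarily close to it. Each time then lies in at most one $I_k$, so
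\[
\|\nabla(u-u_*)(t)\|_{L^2(\T)}\le12\qquad\text{for all }t .
\]
By \eqref{energy} the energy is bounded. This proves that 2 implies 1 in Theorem \ref{bounded}, along with the final statement of that theorem. \qed

\section{The energy cannot be bounded in Theorem \ref{main}}\label{proof_converse}

Here we prove that 1 implies 2 in Theorem \ref{bounded}. The argument is the one behind the uniqueness theorems of \cite{freire} and \cite{rupflin}, applied at a well-chosen time. Let $u$ be a weak solution of bounded energy into any closed target, which we now embed isometrically. It suffices to show that every time interval contains a smaller open interval on which $u$ is smooth.

The map $t\mapsto u(t)$ is continuous into $L^2$, and therefore weakly continuous into $W^{1,2}$. So $E(u(t))$ is a finite lower semicontinuous function of $t$. By Baire's theorem, it is continuous at a dense set of times. Let $t_0$ be one of them. Then $u(t)\to u(t_0)$ strongly in $W^{1,2}$ as $t\to t_0$. Given $\ep>0$, we can therefore find $R>0$ and a compact interval $I$ about $t_0$ such that
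\[
\int_{B_R(x)}|\nabla u(t)|^2\le\ep\qquad\text{for all }x\in\T,\ t\in I .
\]

For almost every $t$, the map $u(t)$ solves \eqref{riv}. Theorem \ref{STthm} gives $u(t)\in W^{2,4/3}\subset W^{1,4}$, and then \eqref{flow} gives $u(t)\in W^{2,2}$. By \eqref{flow} and \eqref{lady}, for almost every $t\in I$,
\[
\int_\T|\nabla^2u|^2=\int_\T|\Delta u|^2\le2\int_\T|\partial_tu|^2+C\ep\int_\T\big(|\nabla^2u|^2+R^{-2}|\nabla u|^2\big).
\]
For small $\ep$ we can absorb the second derivatives on the right, and so $\nabla^2u\in L^2(\T\times I)$. By Theorem \ref{struwethm}, $u$ is smooth on $\T\times(t_0,t_1)$ for some $t_1>t_0$. \qed

\appendix
\section{Background and supporting results}

\subsection{The Laplacian on weighted spaces}\label{weighted}

Let $C^{j,1/2}_\mu$ be the space of functions $F$ on $\R^2$ for which the rescalings
\[
y'\mapsto\jy^{-\mu}F\big(y+\tfrac12\jy y'\big)
\]
are bounded in $C^{j,1/2}$ of the unit disc, uniformly in $y$. For $\mu>0$ not an integer,
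\[
\Delta:C^{2,1/2}_\mu\to C^{0,1/2}_{\mu-2}
\]
is onto, and its kernel consists of the harmonic polynomials of degree less than $\mu$.

To solve $\Delta U=F$, integrate $F(y')$ against $\frac1{2\pi}\log|y-y'|$, after subtracting from this kernel, for $|y'|\ge1$, its Taylor polynomial in $y$ of degree $\lfloor\mu\rfloor$ at $y=0$. The result is $O(\jy^\mu)$, and Schauder estimates \cite{gt} control its derivatives. The description of the kernel is Liouville's theorem.

\subsection{Second variation of a great sphere}\label{secondvar}

Consider the inclusion of a great $S^2$ in the round $S^5$. Write a variation field as $X+\phi$, where $X$ is tangent to $S^2$ and $\phi$ takes values in the constant normal space $\R^3$. The second variation of the energy (see \cite{smith}) is
\[
Q_0(X)+\int_{S^2}|\nabla\phi|^2-2|\phi|^2,\qquad Q_0(X)=\int_{S^2}|\nabla X|^2-|X|^2 .
\]
Integration by parts shows that $Q_0(X)$ is half the squared $L^2$ norm of the trace-free part of the Lie derivative of the metric along $X$. So $Q_0(X)\ge0$, with equality exactly when $X$ is conformal.

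\subsection{Regularity for Rivi\`ere's equation and for the flow}

\begin{theorem}[Sharp and Topping {\cite[Theorem 1.1]{ST}}]\label{STthm}
Let $B_1\subset\R^2$ be the unit disc, $1<p<2$, $\Omega\in L^2(B_1,so(n)\otimes\R^2)$ and $f\in L^p(B_1,\R^n)$. Every weak solution $u\in W^{1,2}(B_1,\R^n)$ of \eqref{riv} belongs to $W^{2,p}_{loc}(B_1)$.
\end{theorem}

For $u\in W^{2,2}(\T)$ and small $R$, we have the local form of Ladyzhenskaya's inequality (see \cite[\S3]{struwe}):
\begin{equation}\label{lady}
\int_\T|\nabla u|^4\le C\Big(\sup_{x}\int_{B_R(x)}|\nabla u|^2\Big)\int_\T\big(|\nabla^2u|^2+R^{-2}|\nabla u|^2\big).
\end{equation}

\begin{theorem}[Struwe {\cite[Theorem 4.1]{struwe}}]\label{struwethm}
For $W^{1,2}$ initial data from a closed surface to a closed manifold, the harmonic map flow has a solution on some interval $[0,t_1]$ which has bounded energy, has $\partial_tu,\nabla^2u\in L^2$, and is smooth for $t>0$. Any other solution with these integrability properties and the same initial data agrees with it while both exist.
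\end{theorem}

\end{document}
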